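# A 290-Theorem for all real quadratic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** The *level* of a totally positive integer is the largest number of totally positive integers of which it is a sum. We prove one universality criterion for all real quadratic fields: it suffices to represent the elements whose level is at most a constant times a fixed power of the logarithm of a nearby partial quotient. Hence the size of the criterion set is bounded almost linearly by the number of indecomposables, and critical elements have norm $O(\Delta\log^{26}\Delta)$. Both bounds are optimal up to the logarithms. For diagonal forms, the level is bounded by an absolute constant. We show that no such constant exists for classical forms.

## 1. Introduction

A positive definite integral quadratic form is *universal* if it represents all positive integers, as the sum of four squares does. Two theorems decide this property by a finite test [Bh, BH].

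**15-Theorem and 290-Theorem** (Conway–Schneeberger, Bhargava–Hanke). *A positive definite integral quadratic form is universal if it represents $1,\dots,290$. If it is classical, that is, if its cross-terms are even, then $1,\dots,15$ suffice.*

Over a totally real field $K$, a universal form has to represent all totally positive integers. Chan and Oh [CO2] proved that a finite test always exists. Kala, Krásenský and Romeo [KKR] showed that there is a unique minimal one up to squares of units. This is the *criterion set* $\mathcal C_K$, and its elements are called *critical*. The versions for diagonal and classical forms satisfy $\mathcal C_K^{\rm diag}\subset\mathcal C_K^{\rm cl}\subset\mathcal C_K$.

Little is known about these sets even for real quadratic fields. Lee [Le] found the classical criterion for $\mathbb Q(\sqrt5)$. Krásenský and Romeo [KR] obtained conjectural criteria for $\mathbb Q(\sqrt2)$ and $\mathbb Q(\sqrt3)$. They asked for good bounds on the size of $\mathcal C_K$, on its largest norm, and on the ranks of escalators. Recently, Kala, Man, Visser and Yatsyna [KMVY] proved that critical elements have norm at most $\exp((24\Delta)^{486})$ when the discriminant $\Delta$ is large. They also determined the criteria of $\mathbb Q(\sqrt{n^2-1})$ for large $n$ with $n^2-1$ squarefree. There $\#\mathcal C_K=58$, so the discriminant alone does not govern the size.

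We measure the criterion additively. Let the *level* $\operatorname{lev}(\alpha)$ be the largest number of totally positive integers with sum $\alpha$. Over $\mathbb Q$ we have $\operatorname{lev}(n)=n$, so the 290-Theorem is a bound on levels.

Elements of level $1$ are called *indecomposable*. In a real quadratic field $\mathbb Q(\sqrt D)$, they are the lattice points on an infinite convex polygon. The lattice lengths of its edges are the odd-indexed partial quotients of $\sqrt D$, or of $(1+\sqrt D)/2$ if $D\equiv1\pmod 4$. Let $\ell(\alpha)$ be the length of the edge met by the ray through $\alpha$; at a vertex, take the shorter edge.

**Theorem 1.1.** *There is an absolute constant $C$ with the following property. A quadratic lattice over any real quadratic field is universal if and only if it represents every totally positive integer $\alpha$ with*
$$\operatorname{lev}(\alpha)\le C\,(\log 2\ell(\alpha))^{13}.$$

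No assumption is made on the class number or the units, and the lattice need not be classical or free. For diagonal forms the logarithm disappears.

**Theorem 1.2.** *There is an absolute constant $C$ such that a diagonal form over any real quadratic field is universal if and only if it represents every totally positive integer of level at most $C$.*

Over $\mathbb Q$, diagonal and classical forms have the same criterion. One might therefore expect Theorem 1.2 to hold for classical forms. It does not.

**Theorem 1.3.** *For every $k\ge3$, there are infinitely many real quadratic fields $K$ for which $\mathcal C_K^{\rm cl}$ contains an element $\alpha$ with $\operatorname{lev}(\alpha)=k$ and $\log\log\ell(\alpha)\ll k\log k$.*

For the three invariants of [KR] we obtain the following. Let $\iota$ be the number of indecomposables of $K$ up to squares of units.

**Corollary 1.4.** *For every real quadratic field $K$, with absolute implied constants:*

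1. *$\#\mathcal C_K\ll\iota(\log2\iota)^{26}$ and $\#\mathcal C_K^{\rm diag}\ll\iota$.*
2. *Elements of $\mathcal C_K$ have norm $\ll\Delta(\log\Delta)^{26}$, and elements of $\mathcal C_K^{\rm diag}$ have norm $\ll\Delta$.*
3. *Every escalator has rank $\ll\iota(\log2\iota)^{26}$.*

Apart from the logarithms, all these bounds are attained (Section 7). Unlike the constants in [KMVY], ours are ineffective, because Section 4 uses compactness.

After the preliminaries, Section 3 treats elements far from the vertices of the polygon, and Section 4 treats those near a vertex. Sections 5 and 6 prove Theorems 1.2 and 1.3.

## 2. Preliminaries and notation

Throughout, $K$ is a real quadratic field with ring of integers $\mathcal O$, and $\mathcal O^+$ is the set of totally positive integers. We write $\alpha'$ for the conjugate and $\mathrm N$ for the norm. The relations $\preceq$ and $\prec$ mean $\le$ and $<$ in both embeddings. Implied constants are absolute unless stated otherwise.

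### Quadratic forms and lattices

A *lattice* is a finitely generated torsion-free $\mathcal O$-module $L$ with a quadratic map $Q\colon L\to\mathcal O$ that is totally positive on nonzero vectors. We put
$$B(v,w)=Q(v+w)-Q(v)-Q(w),$$
which is twice the usual bilinear form. The lattice is *classical* if $B$ takes values in $2\mathcal O$. By the triangle inequality,
$$Q(v_1),\dots,Q(v_n)\preceq\gamma\quad\Longrightarrow\quad Q(\pm v_1\pm\dots\pm v_n)\preceq n^2\gamma.\tag{2.1}$$

### Indecomposables, edges

We use the following facts from [DS, HK]. The indecomposables form a sequence $(\beta_i)_{i\in\mathbb Z}$ in which consecutive terms are a $\mathbb Z$-basis of $\mathcal O$. Every element of $\mathcal O^+$ is a nonnegative integral combination of two consecutive terms. Moreover, $\beta_{i-1}+\beta_{i+1}=c_i\beta_i$ with integers $c_i\ge2$.

We call $\beta_i$ a *vertex* if $c_i\ge3$. An *edge* of length $\ell$ is an arithmetic progression $\beta_i,\dots,\beta_{i+\ell}$ joining consecutive vertices. The lengths of the edges, taken modulo squares of units, add up to $\iota$.

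Fix an edge and number it $\beta_0,\dots,\beta_\ell$, in either direction. Put $\eta=\beta_1-\beta_0$ and $c=c_0$. Write $x=p(x)\beta_0+q(x)\eta$, and identify $x$ with $(p(x),q(x))$. Then $\beta_j=(1,j)$ for $0\le j\le\ell$, and $\beta_{-1}=(c-1,-1)$.

Since all $c_i\ge2$, a linear functional equal to $1$ on two consecutive indecomposables is at least $1$ on all of them. Applying this to our edge and to its neighbour gives
$$p\ge1,\qquad p+(c-2)q\ge1,\qquad p+q\ge1\qquad\text{on }\mathcal O^+.\tag{2.2}$$
The third inequality is a convex combination of the first two.

Thus $p\circ Q$ and $(p+q)\circ Q$ are positive definite integral forms on the $\mathbb Z$-module $L$. If $Q(v),Q(w)\preceq\gamma$, the Cauchy–Schwarz inequality gives
$$|p(B(v,w))|\le2p(\gamma),\qquad |(p+q)(B(v,w))|\le2(p+q)(\gamma).\tag{2.3}$$

Given $\alpha\in\mathcal O^+$, we always choose the edge and its direction so that
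$$\alpha=(k,b),\qquad J:=b/k\in[0,\ell/2].\tag{2.4}$$
Then $\alpha$ is a sum of $k$ points of the edge, so $\operatorname{lev}(\alpha)=k$ by (2.2). For $\gamma=\alpha/k=(1,J)$ we have
$$\beta_j\preceq2\gamma\qquad(0\le j\le2J),\tag{2.5}$$
because $2\gamma-\beta_j=(1,2J-j)$ lies on the edge.

### A local–global principle

**Theorem 2.1.** *Let $M$ be a positive definite $\mathbb Z$-lattice of rank at least $4$, let $\Gamma$ be a coset of $M$ in $\mathbb QM$, and let $E>0$. Every sufficiently large rational number $n$ that is represented by $\Gamma$ locally at all primes, and has valuation at most $E$ at the finitely many anisotropic primes of $M$, is represented by $\Gamma$.*

This is [CO1, Thm. 4.9], where the case of rank $4$ is stated with a primitivity condition. To deduce our version, split $\Gamma$ into cosets $v+gM$, where $g$ is a high power of the product of the anisotropic primes. Local representations of bounded valuation are then primitive in $\mathbb Zv+gM$ at these primes.

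### Criterion sets, truants

A *truant* of $L$ is a non-represented element of $\mathcal O^+$ of least norm. By [KKR, Prop. 3.1, Thm. 3.3], $\mathcal C_K$ is the set of truants of all lattices, and every set that tests universality contains it. The same holds for classical and for diagonal lattices.

A *level truant* of $L$ is a non-represented element of least level. Every non-universal lattice has one. To prove Theorems 1.1 and 1.2, it therefore suffices to bound the levels of level truants.

## 3. Frames, long edges

The following two propositions, in the notation (2.4), together prove Theorem 1.1.

**Proposition 3.1.** *There is an absolute constant $J_0$ such that every level truant with $J\ge J_0$ satisfies $k\ll(\log J)^{13}$.*

**Proposition 3.2.** *For every $J_0$ there is a $k_0$, independent of the field and the lattice, such that every level truant with $J\le J_0$ satisfies $k\le k_0$.*

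We prove the first one here and the second one in Section 4.

A *$t$-frame* with value $h\ne0$ consists of pairwise orthogonal vectors $z_1,\dots,z_t$ with $Q(z_i)=h$. The idea is to represent $\alpha-sh$ by a vector $v$, and then to represent $sh$ inside the frame, orthogonally to $v$. Since $v$ depends on $s$, we need a value of $s$ that works for every $v$.

**Lemma 3.3.** *There is an absolute constant $C_1$ with the following property. Let $t\ge48$ be divisible by $4$, and let $\varphi\colon\mathbb Z^t\to\mathbb Z^2$ be linear with coefficients bounded by $H\ge1$. Then every even $s\ge C_1t^6H^{400/t}$ equals $|x|^2$ for some $x\in\ker\varphi$.*

*Proof.* Siegel's lemma says that $e$ homogeneous equations in $n>e$ unknowns, with integral coefficients bounded by $A\ge1$, have a nonzero integral solution with entries bounded by $(nA)^{e/(n-e)}$. Put $Y=(t^2H)^{24/(t-24)}$, so that $Y\ll H^{48/t}$.

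Identify $\mathbb Z^t$ with $\Lambda^{t/4}$, where $\Lambda$ is the ring of quaternions with integer coordinates. The condition $\varphi(\Lambda x)=0$ amounts to $8$ equations with coefficients bounded by $H$. It has a solution $x\ne0$ with entries at most $\min(tH,Y)$. Put $n=|x|^2\le tY^2$.

The conditions $\varphi(\Lambda y)=0$ and $y\perp\Lambda x$ amount to $12$ equations with coefficients bounded by $tH$. They have linearly independent solutions $y_1,\dots,y_{t/2+1}$ with entries at most $Y$. Indeed, require each new solution to vanish at one chosen nonzero coordinate of every earlier one. This leaves at least $t/2$ unknowns.

Let $R$ be the set of integral vectors in the rational span of the $y_i$. Modulo any prime $\pi$, it has dimension greater than $t/2$. So it contains $y,z$ with $\pi\nmid y\cdot z$. One of $|y|^2,|z|^2,|y+z|^2$ is then not divisible by $\pi$ if $\pi$ is odd, and not divisible by $4$ if $\pi=2$.

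By the Chinese remainder theorem, there is a $y\in R$ such that $n_1=|y|^2$ is divisible neither by $4$ nor by an odd prime factor of $n$. Subtracting multiples of the vectors $2ny_i$ preserves this, so we may assume $n_1\le t^3n^2Y^2$. Thus
$$\gcd(n,n_1)\mid2,\qquad nn_1\le t^6Y^8\ll t^6H^{400/t}.$$
Every even $s\ge nn_1$ equals $an+a_1n_1$ with integers $a,a_1\ge0$. By the four-square theorem, there are $u,u_1\in\Lambda$ of norms $a,a_1$. The vector $ux+u_1y$ lies in $\ker\varphi$ and has squared length $s$. ∎

**Lemma 3.4.** *Let $\alpha=(k,b)$ be a level truant of $L$. Suppose that $L$ contains a $t$-frame with value $h$, where $t\ge48$ and $4\mid t$. If $s$ is even and $sh\prec\alpha$, then*
$$s<C_1t^6(2k+2b)^{400/t}.$$

*Proof.* We may assume $s>0$. Then $\alpha-sh$ has level less than $k$, so it equals $Q(v)$ for some $v\in L$. In the coordinates $p$ and $p+q$, the map $x\mapsto B(v,\sum x_iz_i)$ has coefficients bounded by $2k+2b$, by (2.3). If the inequality failed, Lemma 3.3 would give an $x$ in its kernel with $|x|^2=s$. Then $Q(v+\sum x_iz_i)=\alpha$, a contradiction. ∎

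A long edge forces large rank, by the count of short vectors used in [Ya, KT]. We turn this rank into a frame with a small value.

*Proof of Proposition 3.1.* Assume that $k>1$ and that $J$ is large. Let $t$ be the least multiple of $4$ with $t\ge\log J$. Put
$$n=9t^3,\qquad\sigma=7n,\qquad X=8\sigma^2t\ll t^7.$$
By (2.3), for vectors with $Q(v),Q(w)\preceq X\gamma$, the element $B(v,w)$ takes fewer than $J^2$ values. The same is true of $Q(v)$.

*Step 1: independent vectors.* Choose $v_j$ with $Q(v_j)=\beta_j$ for $0\le j\le J$, and let $\rho$ be the rank of their $\mathbb Z$-span. The vectors of this span with $p\circ Q=1$ form a simply laced root system, which has at most $4\rho^2$ roots. Hence $\rho\ge\sqrt J/2$. Keep $\rho$ independent vectors $v_j$.

*Step 2: orthogonal vectors.* We construct nonzero, pairwise orthogonal $w_1,\dots,w_n$ with $Q(w_i)\preceq8\sigma^2\gamma$. Suppose that $w_1,\dots,w_{i-1}$ are chosen. The number of sums of $\sigma$ distinct vectors $v_j$ is
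$$\binom\rho\sigma\ge(\rho/\sigma)^\sigma\ge J^{\sigma/3}>J^{2n}.$$
So two of these sums have the same inner products with $w_1,\dots,w_{i-1}$. Let $w_i$ be their difference. The bound on $Q(w_i)$ follows from (2.1) and (2.5).

*Step 3: equal values.* There are at least $(9t^2)^t>J^2\,t!\,(t-1)^t$ subsets $A\subset\{1,\dots,n\}$ of size $t$. More than $t!\,(t-1)^t$ of them have the same sum $\sum_{i\in A}Q(w_i)$.

By the sunflower lemma [ER], among so many sets of size $t$ there are distinct $A_1,\dots,A_t$ whose pairwise intersections all equal one set $A_0$. The vectors $z_j=\sum_{i\in A_j\setminus A_0}w_i$ form a $t$-frame with a value $h\preceq X\gamma$.

Apply Lemma 3.4 with the largest even $s<k/X$. We have $2k+2b=2k(J+1)$ and $t\ge\log J$, so $k\ll t^{13}k^{400/t}$. For $t\ge800$, this gives $k\ll t^{13+10400/t}\ll t^{13}$. ∎

## 4. Truants near a vertex

This section proves Proposition 3.2. Suppose that it fails. Then there are fields $K_\nu$ and lattices $L_\nu$ with level truants $\alpha_\nu=(k_\nu,b_\nu)$ such that $k_\nu\to\infty$ and $b_\nu\le J_0k_\nu$. Identify each ring of integers with $\mathbb Z^2$ by the coordinates $(p,q)$.

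After passing to a subsequence, we may assume the following:

- $b_\nu/k_\nu$ tends to a limit $J_\infty$;
- each of $\ell_\nu$ and $c_\nu$ is constant or tends to infinity;
- each $x\in\mathbb Z^2$ is totally positive either for all large $\nu$ or for no large $\nu$.

Let $S$ be the set of points that are eventually totally positive. It contains $(n,0)$ for all $n\ge1$, and by (2.4) it contains every $\alpha_\nu$.

### The limit lattice

A point $x\in S$ has level at most $p(x)$. So for large $\nu$ it is represented by some $v_{\nu,x}\in L_\nu$. For fixed $x,y$, the points $B(v_{\nu,x},v_{\nu,y})\in\mathbb Z^2$ are bounded, by (2.3) with $\gamma=x+y$. A diagonal argument makes all of them eventually constant.

These values define a quadratic map $Q$, with values in $\mathbb Z^2$, on the free abelian group with basis $S$. An element with $p\circ Q=0$ corresponds to the zero vector of $L_\nu$ for large $\nu$. Let $V$ be the quotient by these elements.

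Then $P=p\circ Q$ is positive definite on $V$, and $Q(V)=S\cup\{0\}$. Every finitely generated subgroup of $V$ embeds isometrically in $L_\nu$ for large $\nu$. Consequently:

$(*)$ *No finitely generated subgroup of $V$ represents infinitely many $\alpha_\nu$.*

Since $P$ is integral and positive definite, subgroups of finite rank are finitely generated. As $V$ represents all $\alpha_\nu$, it has infinite rank.

### Frames in the limit

Put $t=800$. We claim that every subgroup of $V$ of infinite rank contains a $t$-frame.

Choose $24t$ nonzero, pairwise orthogonal vectors in it. Let $\theta\in\mathbb Q$ be a median of the slopes $q/p$ of their values. Divide the vectors into $4t$ groups of six, each with three slopes at most $\theta$ and three slopes at least $\theta$. By Meyer's theorem, $(q-\theta p)\circ Q$ has a nontrivial zero in the span of each group.

This gives $4t$ orthogonal vectors with values on the ray through $(1,\theta)$. A positive definite quaternary form represents $1$ over $\mathbb Q$, so any four of them represent $(1,\theta)$ rationally. Clearing denominators proves the claim.

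Let $h$ be the value of any $t$-frame in $V$. By Lemma 3.4, the even $s$ with $sh\prec\alpha_\nu$ satisfy $s=O(\sqrt{k_\nu})$. This excludes the following three cases. In each of them, there is an $\varepsilon>0$ with $sh\prec\alpha_\nu$ for all large $\nu$ and $0\le s\le\varepsilon k_\nu$.

- $J_\infty>0$. Then $(1,J_\infty)$ is interior to the cone spanned by $(1,0)$ and some $(1,j)\in S$.
- $J_\infty=0$ and $c_\nu=c$ is constant. Then $(1,0)$ is interior to the cone spanned by $(c-1,-1)$ and $(1,1)$.
- $J_\infty=0$ and $q(h)=0$. Then $\alpha_\nu-sh$ stays in the cone spanned by $(1,0)$ and $(1,1)$.

Therefore $b_\nu/k_\nu\to0$, $c_\nu\to\infty$, and no $t$-frame has $q(h)=0$.

### The boundary case

By (2.2) and $c_\nu\to\infty$, the form $q\circ Q$ is positive semidefinite on $V$. Let $M$ be its radical. It contains no $t$-frame, so it has finite rank. Also $(M,P)$ represents all positive integers, so its rank is at least $4$. Fix a $t$-frame orthogonal to $M$, with value $h=(h_1,h_2)$, where $h_2>0$.

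For $y\in V$, let $y^*\in\mathbb QM$ be its orthogonal projection with respect to $P$. It lies in the dual $M^\#$ of $M$ with respect to $p\circ B$. For $x\in M$,
$$Q(y+x)=Q(y)+\bigl(P(y^*+x)-P(y^*),\,0\bigr).\tag{4.1}$$

Put $d=[M^\#:M]$, and choose $y_\nu\in V$ with $Q(y_\nu)=\alpha_\nu$. Pass to a subsequence along which:

- the coset $\Gamma=y_\nu^*+M$ is constant;
- $\alpha_\nu$ is constant modulo $2h_2d^2$;
- $b_\nu$ is constant or tends to infinity;
- the numbers $e_\nu=k_\nu-b_\nu h_1/h_2-P(y_\nu^*)$ are all equal or all distinct.

Define
$$s_{\mu\nu}=\frac{b_\nu-b_\mu}{h_2},\qquad n_{\mu\nu}=k_\nu-\frac{b_\nu h_1}{h_2}-e_\mu.$$
Then
$$\alpha_\nu=\alpha_\mu+\bigl(n_{\mu\nu}-P(y_\mu^*),\,0\bigr)+s_{\mu\nu}h.$$

Fix $\mu$ and let $\nu\to\infty$. The even integer $s_{\mu\nu}$ is zero or tends to infinity. By Lemma 3.3, $s_{\mu\nu}h$ is eventually represented by a vector in the span of the frame that is orthogonal to $y_\mu$. If moreover $n_{\mu\nu}\in P(\Gamma)$, then (4.1) shows that $\alpha_\nu$ is represented by the group generated by $y_\mu$, $M$ and the frame.

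To contradict $(*)$, it thus suffices to find finitely many indices $\mu$ such that, for each large $\nu$, one of them has $n_{\mu\nu}\in P(\Gamma)$.

If the $e_\nu$ are all equal, then $n_{\mu\nu}=P(y_\nu^*)\in P(\Gamma)$, and we are done. Suppose that they are distinct. We have $n_{\mu\nu}\to\infty$ and $n_{\mu\nu}-P(y_\mu^*)\in d^2\mathbb Z$. We check that $n_{\mu\nu}$ is represented by $\Gamma$ at every prime $\pi$.

If $\Gamma_\pi=M_\pi$, then $n_{\mu\nu}\in\mathbb Z_\pi=P(M_\pi)$, since $M$ is universal. Otherwise $y_\mu^*\notin dM_\pi^\#$. So there is an $x\in M$ for which $p(B(y_\mu^*,x))$ has smaller valuation than $d$. By Hensel's lemma, $P(y_\mu^*+\tau x)$ with $\tau\in\mathbb Z_\pi$ takes every value in $P(y_\mu^*)+d^2\mathbb Z_\pi$.

Finally, let $M$ have $a$ anisotropic primes, and fix $a+1$ indices $\mu$. The differences between the corresponding numbers $n_{\mu\nu}$ are nonzero and independent of $\nu$. So for a suitable constant $E$, each anisotropic prime has valuation greater than $E$ at no more than one of these numbers. Theorem 2.1 therefore applies to at least one of them. This contradicts $(*)$, and proves Proposition 3.2 and Theorem 1.1. ∎

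## 5. The criterion for diagonal forms

In a diagonal form, vectors with disjoint supports are orthogonal, so frames are much easier to find. Theorem 1.2 follows from Proposition 3.2 and the next statement.

**Proposition 5.1.** *If $J$ exceeds an absolute constant, then every level truant of a diagonal form has $k\le6$.*

*Proof.* Suppose that $k\ge7$, and let the form be $\sum a_ix_i^2$. Put $m=\lfloor J\rfloor$. Each $\beta_j$ with $0\le j\le2m$ is indecomposable, so it is represented using one variable, say the one with index $i(j)$. One variable gives a $\mathbb Z$-lattice of rank $2$, which has at most six vectors with $p\circ Q=1$. Hence each index occurs for at most three values of $j$.

There are at least $m^2$ triples in $[0,2m]^3$ with $j_1+j_2+j_3=3m$. At most $9(2m+1)$ of them repeat an index. Choose a maximal family of $T$ triples using $3T$ distinct indices. These indices belong to at most $9T$ values of $j$, and each value occurs in at most $3(2m+1)$ triples. By maximality,
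$$m^2\le(9+27T)(2m+1).$$
So $T\ge J/100$ for large $J$. The triples give a $T$-frame whose vectors have disjoint supports. Its value is $h=(3,3m)$, and $h\preceq6\gamma$ by (2.5).

If $k<T$, write $\alpha-h=Q(v)$. By (2.2), $v$ has fewer than $k$ nonzero coordinates. So some frame vector $z$ has support disjoint from that of $v$, and $Q(v+z)=\alpha$, a contradiction.

If $k\ge T$, then $b=kJ\le100k^2$. Apply Lemma 3.4 with $t=1600$ and the largest even $s<k/6$. It gives $k\ll\sqrt k$, which is false for large $J$. ∎

## 6. Critical elements of large level

We take one basis vector for every possible summand of $\alpha$, and choose the inner products so that no combination represents $\alpha$. The main work is done over $\mathbb Z$.

**Proposition 6.1.** *Let $k\ge3$ and $\log\log N\ge C_2k\log k$, where $C_2$ is a large absolute constant. Let $I$ be the set of integer pairs $i=(m_i,j_i)$ with $1\le m_i<k$ and $0\le j_i\le N$. Put $P(x)=\sum m_ix_i^2$.*

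*There are an integer $0\le b\le N$ and a form $F(x)=\sum_{i,l}g_{il}x_ix_l$, with a symmetric integral matrix and $g_{ii}=j_i$, such that:*

1. *$-|x|^2/(2k)\le F(x)\le N^3|x|^2$ for all $x\in\mathbb R^I$;*
2. *no $x\in\mathbb Z^I$ satisfies $P(x)=k$ and $F(x)=b$.*

*Proof of Theorem 1.3.* Take the least admissible integer $N$, and put
$$\ell=2N^3+1,\qquad w=2k-1,\qquad A=w(\ell w+2),\qquad E=\ell w+1.$$
Then $E^2-A\ell=1$. For large odd $z$, let $\theta$ be a root of $X^2-TX+U$, where $T=E\ell+Az$ and $U=\ell^2+Ez$.

The number $T$ is odd. As a quadratic polynomial in $z$, $\Delta=T^2-4U$ has discriminant $16$. It thus has two distinct linear factors and no fixed square divisor on odd $z$. By the elementary squarefree sieve, $\Delta$ is squarefree for infinitely many odd $z$, and then $\mathcal O=\mathbb Z[\theta]$. In the rest of this proof, $z\to\infty$ and implied constants depend on $k$.

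Put $\eta=w\theta-1$ and $\varepsilon=A\theta-E$, and define
$$\beta_{-1}=1,\qquad\beta_j=\theta+j\eta\quad(0\le j\le\ell),\qquad\beta_{\ell+1}=\varepsilon.$$
From $AU-ET=-\ell$ we get $\mathrm N(\varepsilon)=1$ and $\beta_\ell=\varepsilon\theta'$. The unit $\varepsilon$ is totally positive, and so is $\beta_j=((1+jw)\varepsilon+E-jw)/A$ for $0\le j\le\ell$.

Extend the sequence by $\beta_{j+\ell+2}=\varepsilon\beta_j$. Its numbers $c_j$ have the period $T,2k,2,\dots,2,2k$. Consecutive terms are bases of $\mathcal O$, and their cones cover $\mathcal O^+$. So every indecomposable is some $\beta_j$, and the argument for (2.2) shows that every $\beta_j$ is indecomposable. Thus $\beta_0,\dots,\beta_\ell$ is an edge with $c=2k$, and $\alpha=k\theta+b\eta$ has level $k$.

Let $L_0=\mathcal O^I$ with the classical form $Q=\theta P+\eta F$. For real $x$, property (1) puts the point $(P(x)-|x|^2/(2k),\,F(x))$ in the cone spanned by $\beta_{-1}=(w,-1)$ and $\beta_\ell=(1,\ell)$. So in each embedding, $Q$ is bounded below by $\theta|x|^2/(2k)$.

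Since $\alpha\preceq(k+bw)\theta$, the coordinates of a representation of $\alpha$ have bounded conjugates. For large $\Delta$ they are rational integers, which property (2) excludes. Hence $L_0$ does not represent $\alpha$.

Now let $\beta\in\mathcal O^+$ with $\beta\prec\alpha$. Both $\beta$ and $\alpha-\beta$ have $p<k$, and therefore $q\ge0$ by (2.2). So $\beta\in I$, and $L_0$ represents $\beta$.

Form $L$ from $L_0$ by adding an orthogonal summand $\langle\lambda\rangle$ for each $\lambda\in\mathcal O^+$, up to squares of units, that has smaller norm than $\alpha$ and is not represented by $L_0$. Suppose that $L$ represents $\alpha$. Then $\lambda\xi^2\preceq\alpha$ for one such $\lambda$ and some nonzero $\xi\in\mathcal O$.

We have $\mathrm N(\alpha)\ll U\ll\Delta^{1/2}$, so $|\mathrm N(\xi)|\ll\Delta^{1/4}$. Since $\varepsilon,\varepsilon'\ll\Delta^{1/2}$, some $\xi\varepsilon^{-n}$ has both conjugates $O(\Delta^{3/8})$. For large $\Delta$ it is a rational integer. Then $\lambda\varepsilon^{2n}\prec\alpha$, so $L_0$ represents $\lambda$, a contradiction.

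Thus $\alpha$ is a truant of the classical lattice $L$, and $\alpha\in\mathcal C_K^{\rm cl}$. ∎

The proof of Proposition 6.1 needs three small families. The last one is a family of perfect hash functions, as in [FK]. We write $\|y\|_1=\sum|y_a|$.

**Lemma 6.2.** *Let $A$ be a nonempty finite set.*

1. *There are $O(k\log2|A|)$ "test subsets" of $A$ such that every nonzero $y\in\mathbb Z^A$ with $\|y\|_1\le k+1$ has nonzero sum over one of them.*
2. *There are $O((2k)^kk\log2|A|)$ "test functions" $\lambda\colon A\to\{\pm1,\dots,\pm k\}$ with the following property. If $y\in\mathbb Z^A$ has $\|y\|_1\le k$ and is not a nonzero multiple of a basis vector, then $\sum\lambda(a)y_a=0$ for one of them.*
3. *Let $\Sigma$ be a set of size $\lceil\exp\sqrt{\log N}\rceil$. There are $\rho\ll k\sqrt{\log N}$ maps $h_1,\dots,h_\rho\colon I\to\Sigma$ such that every subset of $I$ of size at most $k$ is mapped injectively by one of them.*

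*Proof.* Choose the members independently and uniformly at random, and use a union bound. There are at most $(2|A|+1)^{k+1}$ vectors $y$ in (1) and (2), and at most $(kN+1)^k$ subsets in (3).

In (1), each choice succeeds with probability at least $1/2$. In (3), each choice fails with probability at most $k^2/|\Sigma|$.

In (2), we may assume $y\ne0$. Fix $a_0$ in its support. The values $\lambda(a_0)=-\operatorname{sgn}(y_{a_0})\sum_{a\ne a_0}|y_a|$, and $\lambda(a)=\operatorname{sgn}(y_a)|y_{a_0}|$ on the rest of the support, give a solution. So each choice succeeds with probability at least $(2k)^{-k}$. ∎

*Proof of Proposition 6.1.* We shall successively choose moduli $M_0,\dots,M_k>6k^2$. Put $W_{-1}=1$ and $W_s=(W_{s-1}M_s)^4$. The *$s$-th digit* of an integer $n$ is
$$\delta_s(n)=\lfloor n/W_{s-1}\rfloor\bmod M_s.$$
The digits $\delta_0,\dots,\delta_s$ can be prescribed independently, and they depend only on $n$ modulo $W_s^{1/4}$. Let $b$ be the least nonnegative integer with $\delta_0(b)=1$ and $\delta_s(b)=3k^2$ for $1\le s\le k$. Then $b<W_k$.

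We shall prescribe some digits of the off-diagonal entries, subject to one rule: $\delta_s(g_{il})$ is prescribed only if $\max(j_i,j_l)>W_s$.

*Step 1: positivity.* We show that any such prescription can be met by a matrix satisfying (1) and
$$|g_{il}|\le\max(j_i,j_l)+1.\tag{6.1}$$
We use nearest-plane rounding [Ba]. Order $I$ by increasing $j_i$, and put $d_i=j_i+1/(2k)$. We construct vectors $f_i=\sum_{l\le i}u_{il}e_l\in\mathbb R^I$ with $|f_i|^2=d_i$ and $u_{ii}^2\ge d_i/2$, and set $g_{il}=f_i\cdot f_l$ for $i\ne l$.

If $j_i\le W_0$, take $f_i=\sqrt{d_i}\,e_i$. Otherwise, for each $l<i$, it suffices to put $f_i\cdot f_l$ in a given residue class with modulus at most $j_i^{1/4}$. Choosing the $u_{il}$ in increasing order of $l$, we achieve this with $|u_{il}|\le j_i^{1/4}/(2u_{ll})$. As $j_i>(6k^2)^4$,
$$\sum_{l<i}u_{il}^2\le\frac{\sqrt{j_i}}2\sum_{l<i}\frac1{d_l}\le\frac{\sqrt{j_i}}2\,k(2k+1+\log j_i)\le\frac{j_i}2.$$
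So $u_{ii}>0$ can be chosen as required. Now $F(x)=|\sum x_if_i|^2-|x|^2/(2k)$, and the Cauchy–Schwarz inequality gives (1) and (6.1).

From now on, suppose that $P(x)=k$ and $F(x)=b$. Then $\|x\|_1\le k$, and $|x|^2\ge2$ because all $m_i<k$. All primes chosen below exceed $6k^2$. They are distinct within each $M_s$, and otherwise as small as possible.

*Step 2: excluding $x$ supported where $j_i>W_0$.* Let $h_tx\in\mathbb Z^\Sigma$ be obtained by summing the coordinates of $x$ over the fibres of $h_t$. Put
$$R(x)=\sum_{t=1}^\rho(k^2+1)^{t-1}|h_tx|^2.$$
This quadratic form has the same value $r$ on every basis vector. For our $x$, its digits in base $k^2+1$ are the numbers $|h_tx|^2$. Choose a prime $\pi_0>(k^2+1)^\rho$.

For $i\in I$, expand the least nonnegative residue of $1-j_i+r$ modulo $\pi_0$ in base $k^2+1$. Let $t(i)\le\rho$ be the first position with a digit greater than $1$, or $1$ if there is none. Put $\sigma(i)=h_{t(i)}(i)$.

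Choose a prime $\pi_{Z,u}$ for each test subset $Z\subset\Sigma$ and each integer $u$ with $0<|u|\le k+1$. Put $M'=k!\,\pi_0\prod\pi_{Z,u}$. The *colour* of $i$ is $\chi(i)=(j_i\bmod M',\,\sigma(i))$. A colour $a$ determines a residue $j_a$ and the values $t(a)$ and $\sigma(a)$. Put $\bar x_a=\sum_{\chi(i)=a}x_i$.

Finally, choose a prime $\pi_\lambda$ for each test function $\lambda$ on the set of colours, and put $M_0=M'\prod\pi_\lambda$. On the variables with $j_i>W_0$, prescribe the digits $\delta_0(g_{il})$ so that
$$
\begin{aligned}
F&\equiv\Bigl(\sum_a\lambda(a)\bar x_a\Bigr)\Bigl(\sum_i\frac{j_ix_i}{\lambda(\chi(i))}\Bigr)&&\pmod{\pi_\lambda},\\
F&\equiv\sum_aj_a\bar x_a^2&&\pmod{k!},\\
F&\equiv\sum_a(j_a-r)\bar x_a^2+R(x)&&\pmod{\pi_0},\\
F&\equiv\sum_aj_a\bar x_a\Bigl(\bar x_a-\frac1u\sum_ix_i\bigl[1_Z(h_{t(a)}(i))-1_Z(\sigma(a))\bigr]\Bigr)&&\pmod{\pi_{Z,u}}.
\end{aligned}
$$
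This is possible by the Chinese remainder theorem. Each right-hand side has diagonal coefficients $j_i$, the second has even cross-terms, and the other moduli are odd.

Now use $F(x)\equiv1\pmod{M_0}$. The first line and Lemma 6.2(2) show that $\bar x=ne_a$ for one colour $a$, with $0<|n|\le k$. The second line gives $n=\pm1$. Changing the sign of $x$, we may take $n=1$.

The third line gives $R(x)\equiv1-j_a+r\pmod{\pi_0}$. Some $h_t$ is injective on the support of $x$, so some digit of $R(x)$ equals $|x|^2\ge2$. By the definition of $t(a)$, we get $|h_{t(a)}x|^2>1$.

Thus $h_{t(a)}x-e_{\sigma(a)}$ is nonzero, and it has a nonzero sum $u$ over some test subset $Z$. Since $\sum x_i=1$, the fourth line gives $F(x)\equiv0\pmod{\pi_{Z,u}}$, a contradiction.

*Step 3: excluding all other $x$.* For $1\le s\le k$, put $W=W_{s-1}$. Call an index $i$ *low* if $j_i\le W$ and *high* if $j_i>W_s$. On the low and high variables, let
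$$G(x)=\sum\lfloor g_{il}/W\rfloor x_ix_l,$$
where the sum omits the pairs of two low indices.

Choose a prime $\pi_{Z,n,u}$ for each test subset $Z$ of the set of low indices and all integers $n,u$ with $|n|\le k$ and $0<|u|\le k$. Let $M_s$ be the product of these primes. Prescribe the digits $\delta_s$ of the off-diagonal entries occurring in $G$ so that
$$G\equiv\Bigl(\sum_{i\text{ high}}\lfloor j_i/W\rfloor x_i\Bigr)\Bigl(\sum_{i\text{ high}}x_i-\frac nu\sum_{l\in Z}x_l\Bigr)\pmod{\pi_{Z,n,u}}.$$
The diagonal coefficients agree, and our rule is respected.

By Step 2, the support of $x$ contains an index with $j_i\le W_0$. It has at most $k-1$ other indices, so it avoids one of the $k$ intervals $(W_{s-1},W_s]$. For this $s$, every index in the support is low or high, and the low part of $x$ is nonzero. Hence the second factor vanishes for some $Z,n,u$, and $\pi_{Z,n,u}\mid G(x)$.

On the other hand, (6.1) gives $|b-WG(x)|\le(W+1)k^2$. Therefore $|G(x)-\lfloor b/W\rfloor|<3k^2$. As $\lfloor b/W\rfloor\equiv3k^2\pmod{M_s}$ and $\pi_{Z,n,u}>6k^2$, this is a contradiction.

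*Step 4: size.* It remains to check that $b\le N$. Put $Y=k\log\log N$. As long as at most $\log N$ primes are used in one modulus, each of them except $\pi_0$ is at most $(\log N)^2$. Lemma 6.2 then gives, in turn,
$$\log M'\le Y^{O(1)}\sqrt{\log N},\qquad\log W_0\le Y^{O(k)}\sqrt{\log N},\qquad\log W_s\le Y^{O(1)}\log W_{s-1}.$$
So $\log W_k$ and the numbers of primes used are all at most $Y^{O(k)}\sqrt{\log N}$. For large $C_2$, this is less than $\log N$. ∎

## 7. Invariants of the criterion set

*Proof of Corollary 1.4.* The cone over an edge of length $\ell$ contains $O(\ell X^2)$ elements of level at most $X$. Summing over the edges modulo squares of units, Theorems 1.1 and 1.2 give (1).

For (2), write $p(x)=\operatorname{Tr}(\delta x)$. Then $\delta$ is a totally positive element of the codifferent, so $\mathrm N(\delta)\ge1/\Delta$. The inequality between the arithmetic and geometric means gives $\mathrm N(\alpha)\le k^2\Delta/4$. It remains to use the standard bound $\ell\le\sqrt\Delta$ on partial quotients.

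An escalator [KR] is built from the zero lattice by repeatedly adding one vector that represents a truant. These truants are distinct critical elements. So its rank is at most $\#\mathcal C_K$, which gives (3). ∎

**Example 7.1.** Let $D=n^2+1$ be squarefree with $n$ odd, and let $\eta=n+\sqrt D$. Up to squares of units there is one edge, formed by the elements $1+j\eta$ with $0\le j\le2n$. Thus $\iota=2n$.

In a classical lattice, vectors representing these elements are orthonormal for $p\circ Q$. So every classical universal lattice has rank greater than $n$; compare [BK]. The diagonal form whose coefficients are the elements of $\mathcal C_K^{\rm diag}$ is universal, hence $\#\mathcal C_K^{\rm diag}>\iota/2$.

The indecomposable $1+n\eta$ has squarefree norm $D=\Delta/4$, so it lies in $\mathcal C_K^{\rm diag}$ by [KKR, Thm. 4.2]. Thus the diagonal bounds in Corollary 1.4 have the right order, and the others are right up to the logarithms.

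Theorems 1.1 and 1.3 leave a gap. Over edges of length at most $\ell$, the largest level of a critical element grows at least like $\log\log\ell/\log\log\log\ell$ and at most like $(\log\ell)^{13}$. We did not try to optimise the exponent.

**Question 7.2.** What is the true order of growth? Can the constants in Theorems 1.1 and 1.2 be made effective?
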